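\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Co}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ve}{\varepsilon}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\wick}[1]{{:}#1{:}}

\begin{document}
\title[Non-integrability of $P(\phi)_2$]{Non-integrability of the $P(\phi)_2$ quantum field theories at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We analyze high-energy collisions in the two-dimensional scalar quantum field theories with polynomial interaction, in infinite volume and in the presence of a mass gap. The leading term of the amplitude is the integral of a Wick polynomial along a light ray, and we prove that this integral is never conserved. It follows that no such theory, at any value of the couplings, is asymptotically complete with a factorizing $S$-matrix.
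\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
This paper concerns scattering for the quantized wave equation
\begin{equation}\label{eq:P}
\partial_t^2\phi-\partial_y^2\phi+\wick{V'(\phi)}=0,
\qquad V(\phi)=\tfrac12m_0^2\phi^2+P(\phi), \tag{P}
\end{equation}
on $\R\times\R$. Here $m_0>0$, and $P$ is a real polynomial of even degree at least four with positive leading coefficient. Wick ordering refers to the Gaussian measure $\mu_0$ with covariance $C=(-\Delta+m_0^2)^{-1}$ on $\R^2$. There is no cutoff and no small parameter. For a polynomial $F$ we abbreviate $\wick{F(\phi(x))}$ to $F(x)$, and we write $F(g)=\int F(x)g(x)\,dx$.

By a \emph{massive vacuum} of \eqref{eq:P} we mean a probability measure $\mu$ on $\mathcal{S}'(\R^2)$, with expectation $\la\,\cdot\,\ra$, which has the following properties.
\begin{enumerate}
\item[(A1)] It is Euclidean invariant and reflection positive.
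\item[(A2)] There are $p_0>1$ and $c_0>0$ such that, in every rectangle $\Lambda$ with sides at least $1$, the law of the field has a density with respect to $\mu_0$ whose $L^{p_0}(\mu_0)$ norm is at most $e^{c_0|\Lambda|}$.
\item[(A3)] For $h\in C_c^\infty(\R^2)$ and every polynomial $A$ in smeared Wick powers,
\begin{equation}\label{eq:SD}
\big\la\big(\phi(-\Delta h)+V'(h)\big)A\big\ra=\la\partial_hA\ra ,
\end{equation}
where $\partial_h$ is the derivative with respect to $\phi$ in the direction $h$.
\item[(A4)] The Hamiltonian $H$ on the Osterwalder--Schrader Hilbert space $\cH$ satisfies $H\ge m>0$ on the orthogonal complement of the vacuum vector $\Omega$.
\end{enumerate}
Fr\"ohlich--Simon \cite{FS} constructed measures satisfying (A1)--(A3) for every $P$. Property (A2) is a weak form of their ultraregularity, and (A3) is the differential form of the Gibbs property. The gap (A4) is known, for example, at weak coupling \cite{GJS}, for $\phi^4$ in a non-zero external field \cite{GRS}, and in the symmetric phase of $\phi^4$ up to the critical coupling \cite{MR}.

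To say what integrability means, we recall the scattering operator. Let $K$ be the momentum operator. Let $\cH_1$ be the sum of the eigenspaces of $(H^2-K^2)^{1/2}$ for its isolated positive eigenvalues, and let $\Gamma(\cH_1)$ be the symmetric Fock space. The Haag--Ruelle theory \cite{Hepp,HPR} gives isometries $W_\pm:\Gamma(\cH_1)\to\cH$, and the scattering operator is $S=W_+^*W_-$. We call the theory \emph{integrable} if the following condition holds:

\medskip
\textit{Both $W_+$ and $W_-$ are onto, and for every Borel set $E\subset\R^2$ the operator $S$ conserves the number of particles with energy-momentum in $E$.}
\medskip

The first requirement is asymptotic completeness. The second says that no particle is produced and that the set of momenta is unchanged. It is the selection rule of factorized scattering \cite{Parke,ZZ}, diagonal or not. Interacting local theories with both properties exist, by the work of Lechner \cite{Lechner}. The theories \eqref{eq:P} have long been expected not to be among them.

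Let us summarize the evidence. For the classical equation, Dodd--Bullough \cite{DB} and Zhiber--Shabat \cite{ZS} showed that higher conservation laws and symmetries single out quadratic and exponential potentials. In perturbation theory, Aref'eva--Korepin \cite{AK} found the cancellations which suppress particle production in the sine-Gordon model. Following Dorey \cite{Dorey}, Gabai--Maz\'a\v{c}--Shieber--Vieira--Zhou \cite{GMSVZ} showed that, for the interaction $m_0^2\sum_{n\ge3}v_n\phi^n/n!$, the absence of tree-level production forces
\[
v_{n+2}=v_3v_{n+1}+(v_4-v_3^2)v_n,\qquad n\ge3,
\]
and leads to the sine-Gordon, sinh-Gordon and Bullough--Dodd models; see also Dorey--Polvara \cite{DP}. For the constructed quantum theories, Osterwalder--S\'en\'eor \cite{OSe} and Eckmann--Epstein--Fr\"ohlich \cite{EEF} proved that perturbation theory is asymptotic to $S$. Hence a non-zero tree amplitude survives when the coupling is small enough.

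None of these arguments reaches strong coupling. There the bound states and their couplings are unknown, and an amplitude which is non-zero at tree level might vanish for special coefficients of $P$. The theorem of Aks \cite{Aks}, that scattering implies production, has no counterpart in two dimensions. To our knowledge, non-integrability has not been proved for any theory \eqref{eq:P} outside the perturbative regime. Our purpose is to prove it for all of them.

We fix the notation. Put
\[
u=t-y,\qquad v=t+y,\qquad K_\pm=\tfrac12(H\pm K).
\]
Then $e^{i(uK_++vK_-)}$ is the translation group, $K_\pm\ge0$, and $4K_+K_-\ge m^2$ on $\Omega^\perp$. Inner products are linear in the second variable. We write $\omega(X)=\la\Omega,X\Omega\ra$ and $X^\circ=X-\omega(X)$. Semicolons in an expectation denote a joint cumulant. Sharp-time fields are written $F(t,f)$, and $\pi=\partial_t\phi$.

Let $\cP$ be the algebra spanned by $1$ and the real-time products $F_1(x_1)\cdots F_n(x_n)$ smeared with functions in $\mathcal{S}(\R^{2n})$. A quantity depending on a large parameter $R$ is \emph{negligible} if it is $O(R^{-n})$ for all $n$. A family $A_R\in\cP$ is \emph{moderate} if it involves a fixed finite list of products, and each Schwartz seminorm of its test functions grows at most polynomially in $R$. It \emph{lives in} a region $\mathcal{O}_R$ if its test functions are supported in $\mathcal{O}_R^{\,n}$, up to terms whose seminorms are all negligible. A vector $\Phi\in C^\infty(H)$ is \emph{localized} if $\|\Phi-A_R\Omega\|$ is negligible for some moderate family living in $\{|u|,|v|\le R\}$. All vectors in $\cP\Omega$ are localized.

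Our projectile is one quantum of the field $\phi$, moving to the left with momentum of order $\lambda$. Take $\chi\in\mathcal{S}(\R)\setminus\{0\}$ whose Fourier transform $\int e^{-iqy}\chi(y)\,dy$ is supported in $(-2,-1)$. Take $\vartheta\in C_c^\infty((1,2))$ with integral $1$. Set $T=\lambda^{1/4}$, $f_t(y)=\chi(\lambda(y+t))$ and
\begin{equation}\label{eq:J}
J(t)=\pi(t,f_t)-\phi(t,f_t'),\qquad
J^\pm=\frac1T\int_\R\vartheta(\pm t/T)J(t)\,dt .
\end{equation}
The vector $J^-\Phi$ describes the projectile approaching a target $\Phi$, and $J^+\Phi'$ describes it leaving a target $\Phi'$. The first theorem computes the amplitude of this process.

\begin{theorem}\label{thm:born}
In any massive vacuum of \eqref{eq:P}, let $\Phi$ and $\Phi'$ be localized vectors of bounded energy. Then
\begin{multline}\label{eq:born}
\lim_{\lambda\to\infty}i\lambda\Big(\la J^+\Phi',J^-\Phi\ra-\la J^+\Omega,J^-\Omega\ra\la\Phi',\Phi\ra\Big)\\
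=\|\chi\|_2^2\int_\R\la\Phi',V''(t,-t)^\circ\,\Phi\ra\,dt ,
\end{multline}
and the integral converges absolutely.
\end{theorem}

This is an analogue of the high-velocity formula of Enss--Weder \cite{EW}, and a rigorous instance of the eikonal approximation in field theory (cf.\ \cite{BKS}). The integral in \eqref{eq:born} runs over the light ray $v=0$. If the target kept its momentum, the integral would not change when the ray is displaced. The second theorem shows how restrictive this is.

\begin{theorem}\label{thm:rays}
In any massive vacuum of \eqref{eq:P}, let $O$ be a real polynomial. Suppose that
\[
\int_\R\la\Phi',O(u,v)^\circ\,\Phi\ra\,du
\]
is independent of $v$ for all localized $\Phi,\Phi'$ of bounded energy. Then $O$ is a linear combination of
\[
1,\qquad V',\qquad \Theta:=V+\frac1{8\pi}V''.
\]
\end{theorem}

Since $2\le\deg V''<\deg V'<\deg\Theta$, the polynomial $V''$ is not such a combination. From this we deduce the main result.

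\begin{theorem}\label{thm:main}
No massive vacuum of \eqref{eq:P} is integrable. More precisely, if $W_+$ and $W_-$ are onto, then for every sufficiently small $\ve>0$ the operator $S$ does not commute with
\[
k_\ve=d\Gamma\big(K_-\mathbf{1}_{\{K_+>\ve\}}\big).
\]
\end{theorem}

\begin{rem}
Theorems \ref{thm:born} and \ref{thm:rays} assume nothing about particles. In Theorem \ref{thm:main}, asymptotic completeness is part of the property that is refuted; we do not prove it. The particles there are those on isolated mass shells of the vacuum sector, so we make no claim about an $S$-matrix of solitons or of embedded mass shells. We also do not determine whether the inelastic process changes the number of particles or only their momenta.
\end{rem}

\begin{rem}
The condition $V''\in\operatorname{span}\{1,V',\Theta\}$ is a linear differential equation with constant coefficients. The free, sine-Gordon, sinh-Gordon and Bullough--Dodd potentials satisfy it. It is a non-perturbative counterpart of the recursion of \cite{GMSVZ}.
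\end{rem}

The paper is arranged as follows. Section \ref{sec:wick} contains the Euclidean estimates and energy bounds for Wick polynomials. In Section \ref{sec:prop} we show that a localized state looks like the vacuum far out along a light ray. Theorem \ref{thm:born} is proved in Section \ref{sec:born}.

Section \ref{sec:rays} is the core of the paper. We show there that a conserved light-ray integral makes certain generating functions of Euclidean moments rational. The field equation removes some of their poles, and this gives
\[
\int_{\R^2}\la O(x);\underbrace{\phi(0);\dots;\phi(0)}_{k}\ra\,dx=0\qquad\text{for all }k\ge3 .
\]
Two sum rules, proved in Appendix \ref{sec:sum}, and positivity then identify $O$. In Section \ref{sec:main} we compare $J^\pm\Phi$ with scattering states and prove Theorem \ref{thm:main}.

\section{Wick Polynomials}\label{sec:wick}
We begin with Euclidean estimates. The method is integration by parts, as in Glimm--Jaffe \cite{GJ75}. We identify the Euclidean point $(\tau,y)$ with $z=\tau+iy$. The symbol $\ell(d)$ denotes any function of the form $c(1+\log_+(1/d))^c$.

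\begin{prop}\label{prop:reg}
Let $A$ be a polynomial in Wick powers smeared with functions in $C_c^\infty(\R^2)$. For some $\alpha>0$, the function
\[
(x_1,\dots,x_n)\mapsto\la\wick{\phi(x_1)\cdots\phi(x_n)}\,A\ra
\]
has finite $C^{1,\alpha}(\R^{2n})$ norm. The norm is bounded in terms of the degrees, the sup norms of the test functions and the diameters of their supports.
\end{prop}
\begin{proof}
Let $\|g\|_{*,q}$ be the sum of the $L^q$ norms of $g$ over the unit lattice squares. All powers of $C(x)$ are integrable. Hence Young's inequality, hypercontractivity and (A2) give
\[
\|F(g)\|_{L^r(\mu)}\lesssim\|g\|_{*,4/3}\qquad(r<\infty).
\]
In particular, \eqref{eq:SD} extends to Schwartz test functions. Put $D_h=\partial_h-P'(h)$. The recursion for Wick products and \eqref{eq:SD} yield
\[
\la\wick{\phi(g_1)\cdots\phi(g_n)}\,A\ra=\la D_{Cg_1}\cdots D_{Cg_n}A\ra .
\]
Thus our function is a finite sum of expectations of products of Wick polynomials. Each factor is smeared with a product of some of the functions $C(x_i-\cdot)$ and at most one test function of $A$. The map $x\mapsto C(x-\cdot)$ is bounded and H\"older continuous for every norm $\|\cdot\|_{*,q}$ with $q<\infty$. So is $x\mapsto\nabla C(x-\cdot)$ for $q=3/2$. H\"older's inequality finishes the proof.
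\end{proof}

We record three consequences. First, by Wick's theorem every Schwinger function of Wick polynomials is a sum of products of factors $C(z_i-z_j)$ and bounded $C^1$ functions. So it is continuous at distinct points, and
\begin{equation}\label{eq:log}
|\la F_1(z_1)\cdots F_n(z_n)\ra|\le\ell\big(\min_{i\ne j}|z_i-z_j|\big).
\end{equation}
Second, let $X$ and $Y$ be Wick-ordered products of point fields, separated by a strip of width $r\ge1$. Reflection positivity, rotation invariance and (A4) give
\begin{equation}\label{eq:clust}
|\la X;Y\ra|\lesssim e^{-mr}.
\end{equation}
By interpolation with Proposition \ref{prop:reg}, the first derivatives of $\la X;Y\ra$ in the positions also decay exponentially. Third, a partition of unity in $z$ now shows that
\begin{equation}\label{eq:C1}
\int z^n\la F(z);\wick{\phi(z_1)\cdots\phi(z_k)}\ra\,d^2z\quad\text{is a $C^1$ function on }\Co^k .
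\end{equation}

We next pass to operators on $\cH$.

\begin{prop}\label{prop:energy}
Let $F$ be a polynomial of degree $k$, and let $1<p\le2$ and $n>k/2$. Then
\begin{equation}\label{eq:energy}
\|F(0,f)(1+H)^{-n}\|\lesssim\sum_{l\in\mathbb{Z}}\|f\|_{L^p(l,l+1)} .
\end{equation}
\end{prop}
\begin{proof}
We may take $F$ and $f$ real, with $\operatorname{supp}f\subset[0,1]$. Put $X=F(0,f)$, so that $\|X\|_{L^2(\mu_0)}\lesssim\|f\|_p$ by Young's inequality. Let $G=\min\{X^2,M\}$ and $0<\tau\le1$. Consider the bounded positive operator $\mathsf{G}=e^{-\tau H}Ge^{-\tau H}$.

Let $\Psi\in\cH$ come from a bounded functional of the field, and let $G_j$ be the translate of $G$ to the time $2\tau j$. With $q$ conjugate to $p_0$, (A2) gives
\[
\la\Psi,\mathsf{G}^N\Psi\ra\le c_\Psi\la G_1\cdots G_N\ra
\le c_\Psi e^{c_0(2\tau N+1)}\|G_1\cdots G_N\|_{L^q(\mu_0)} .
\]
By Nelson's theorem \cite{Simon}, the free semigroup at time $2\tau$ is a contraction from $L^a$ to $L^{a'}$, where $a=1+e^{-2m_0\tau}$. Moreover $1/a-1/a'=1/r$ with $r=\coth(m_0\tau)$. So the last norm is at most $\|X\|_{L^{2qr}(\mu_0)}^{2N}$.

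The vectors $\Psi$ are dense. Taking $N$-th roots, we obtain
\[
\|\mathsf{G}\|\lesssim\|X\|^2_{L^{2qr}(\mu_0)}\le(2qr)^k\|X\|^2_{L^2(\mu_0)}\lesssim\tau^{-k}\|f\|_p^2 .
\]
As $M\to\infty$ this gives $\|Xe^{-\tau H}\|\lesssim\tau^{-k/2}\|f\|_p$. Integrating against $\tau^{n-1}e^{-\tau}d\tau$ proves \eqref{eq:energy}.
\end{proof}

The real-time fields $\int e^{itH}F(0,h(t,\cdot))e^{-itH}dt$ therefore preserve $C^\infty(H)$. Their vacuum expectation values continue to the Schwinger functions. By Euclidean invariance and symmetry, they are mutually local scalar Wightman fields; see \cite{OS} and \cite[Chapter 19]{GJ}. For a moderate family $A_R$ and any $n$, there is $n'$ such that
\begin{equation}\label{eq:moderate}
\|(1+H)^nA_R(1+H)^{-n'}\|\quad\text{grows at most polynomially in }R .
\end{equation}
This norm is negligible if the test functions are.

Finally, we have the field equation and the canonical relations
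\begin{gather}
\partial_t^2\phi(t,f)=\phi(t,f'')-V'(t,f),\label{eq:eom}\\
[\pi(t,f),F(t,g)]=-iF'(t,fg),\qquad[\pi(t,f),\pi(t,g)]=0 .\label{eq:ccr}
\end{gather}
The commutators are forms on $C^\infty(H)$, and Wick polynomials commute at equal times. To obtain these relations, use \eqref{eq:SD} to compute the second $\tau$-derivative of a Euclidean expectation containing $\phi(\tau,f)F(0,g)$ and other fields at times $|\tau|>1$. The case $F=1$ gives \eqref{eq:eom}. The jump of the first derivative at $\tau=0$ gives the first relation in \eqref{eq:ccr}, and its time derivative gives the second.

The vectors used here form a core for every power of $H$, so the relations extend to $C^\infty(H)$ by \eqref{eq:energy}. The required bound for $\pi$ follows from \eqref{eq:energy}, \eqref{eq:eom} and the Landau inequality
\begin{equation}\label{eq:landau}
\sup_t\|\pi(t,f)\Psi\|^2\le4\sup_t\|\phi(t,f)\Psi\|\,\sup_t\|\partial_t^2\phi(t,f)\Psi\| .
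\end{equation}

\section{Propagation Estimates}\label{sec:prop}
A state with small $K_+$ moves to the left at nearly the speed of light, so it should stay near the ray $v=0$. The next proposition proves this without reference to particles.

\begin{prop}\label{prop:escape}
For every $L\ge1$ there is $\ve_L>0$ with the following property. Let $A,A'$ be moderate families living in $\{|u|\le LR,\ |v|\le R\}$. Assume that $\mathbf{1}_{\{K_+>\ve_L\}}A\Omega$ and $\mathbf{1}_{\{K_+>\ve_L\}}A'\Omega$ are negligible. Let $Y$ be a moderate family living in one of the two regions $\{|u|\le LR,\ \pm v\ge2R\}$. Then
\[
\la A'\Omega,Y^\circ A\Omega\ra\quad\text{is negligible.}
\]
The same holds with $(u,K_+)$ and $(v,K_-)$ interchanged. If the hypotheses are uniform in further parameters, so is the conclusion.
\end{prop}
\begin{proof}
By \eqref{eq:moderate} we may assume that the localizations are exact. We treat the region $v\ge2R$; for the other one, use negative shifts $s$ below. Write $\ve=\ve_L$.

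(Step I.) For $s,s'$ in the closed upper half-plane, put
\[
G(s',s)=\la e^{is'K_+}A'\Omega,\,Y^\circ e^{isK_+}A\Omega\ra .
\]
This function is continuous, holomorphic in $s$ and antiholomorphic in $s'$. By \eqref{eq:moderate}, $|G|\lesssim R^c$.

Let $s,s'\ge s_0:=(2L+1)R$ be real, and let $A_s$ be the translate of $A$ by $s$ in $u$. Then $G=\omega(Y^\circ X)$ with $X=(A'_{s'})^*A_s$, and $X$ commutes with the time translates of $Y$ for $|t|<R$. In this situation Fredenhagen's cluster estimate \cite{Fred} states that
\[
|\omega(Y^\circ X)|\le e^{-mR}\big(\|X\Omega\|\,\|X^*\Omega\|\,\|Y\Omega\|\,\|Y^*\Omega\|\big)^{1/2}.
\]
Its proof uses only these four vectors, so it applies to elements of $\cP$. Hence $|G|\lesssim R^ce^{-mR}$ for $s,s'\ge s_0$.

Seen from a point $\sigma+iR$ with $|\sigma|\le4R$, the half-line $[s_0,\infty)$ has harmonic measure at least $\theta=\theta(L)>0$. The two-constants theorem, applied in each variable, gives
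\begin{equation}\label{eq:twoconst}
|G(\sigma'+iR,\sigma+iR)|\lesssim R^ce^{-m\theta^2R}\qquad(|\sigma|,|\sigma'|\le4R).
\end{equation}

(Step II.) Let $g$ be the convolution of $\mathbf{1}_{[-\ve,2\ve]}$ with the Gaussian density of variance $\ve/R$. Then $0\le g\le1$, and $1-g\le2e^{-\ve R/2}$ on $[0,\ve]$. So we may replace $A\Omega$ and $A'\Omega$ by $g(K_+)A\Omega$ and $g(K_+)A'\Omega$.

Write $g(p)=\int\check g(s)e^{isp}ds$. The function $\check g$ is entire, and
\[
|\check g(\sigma+iR)|\le\ve\exp\Big(\frac{5\ve R}2-\frac{\ve\sigma^2}{2R}\Big).
\]
Move both contours to $\operatorname{Im}s=R$. Use \eqref{eq:twoconst} where it applies and $|G|\lesssim R^c$ elsewhere. This gives
\[
|\la g(K_+)A'\Omega,Y^\circ g(K_+)A\Omega\ra|\lesssim R^{c+1}\big(e^{(5\ve-m\theta^2)R}+e^{-3\ve R}\big).
\]
It remains to take $\ve_L=m\theta^2/10$.
\end{proof}

For $h\in\mathcal{S}(\R^2)$ put $h_s(u,v)=h(u-s,v)$.

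\begin{prop}\label{prop:ray}
Let $F$ be a real polynomial, let $h\in\mathcal{S}(\R^2)$, and let $\Phi,\Phi'$ be localized.
\begin{enumerate}[(i)]
\item The function $s\mapsto\la\Phi',F(h_s)^\circ\Phi\ra$ decreases rapidly.
\item There is a vector $Q_F(h)\Phi\in\cH$, independent of $\Phi'$, such that
\[
\int_\R\la\Phi',F(h_s)^\circ\Phi\ra\,ds=\la\Phi',Q_F(h)\Phi\ra=\la Q_F(\bar h)\Phi',\Phi\ra .
\]
\end{enumerate}
\end{prop}
\begin{proof}
Let $Y$ be moderate in a parameter $U$, and let it live in one of the regions $\{\pm u\ge U/2,\ |v|\le U^{1/4}\}$. We claim that $\la\Phi',Y^\circ\Phi\ra$ is negligible.

Replace $\Phi,\Phi'$ by $A\Omega,A'\Omega$, where $A,A'$ live in $\{|u|,|v|\le U^{1/4}\}$. Since $\Phi,\Phi'\in C^\infty(H)$, their components in $\{K_->U^{1/4}\}$ are negligible. Apply the boost $(u,v)\mapsto(u/b,bv)$ with $b=U^{1/4}/\ve_1$. It divides $K_-$ by $b$ and preserves moderate families. The claim now follows from Proposition \ref{prop:escape}, with $u,v$ interchanged, $L=1$ and $R=\ve_1U^{3/4}/4$.

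Taking $Y=F(h_{\pm U})$ gives (i). For (ii), choose a real $\psi\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$, and put
\[
Q_U=\int\psi(s/U)F(h_s)^\circ ds .
\]
Then $Q_{2U}-Q_U=D_++D_-$, where $D_\pm$ involves only $U\le\pm s\le4U$. We have $D_\pm\Omega=U\gamma_\pm(UK_+)F(h)^\circ\Omega$ with fixed Schwartz functions $\gamma_\pm$. This vector is negligible, because $K_+^{-1}\le4K_-/m^2$ on $\Omega^\perp$. By the claim with $Y=D_\pm^*D_\pm$, the vector $D_\pm\Phi$ is negligible too. Hence $Q_{2^n}\Phi$ converges in norm, and (ii) follows.
\end{proof}

Between vectors of bounded energy, $F(x)$ agrees with a translate of $F(h)$ for a fixed $h\in\mathcal{S}(\R^2)$. Its matrix elements are therefore smooth with bounded derivatives, and (i) applies to them.

\section{Proof of Theorem \ref{thm:born}}\label{sec:born}
\begin{proof}[Proof of Theorem \ref{thm:born}]
By \eqref{eq:J} and \eqref{eq:eom},
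\[
J(t)=e^{2itK_+}J(0)e^{-2itK_+},\qquad\dot J(t)=-V'(t,f_t).
\]
Put $\eta=1/10$, and use \eqref{eq:energy} with $1/p=1-\eta$ together with \eqref{eq:landau}. For $\Psi$ of bounded energy we get, uniformly in $t$,
\begin{equation}\label{eq:Jbounds}
\|J(t)\Psi\|\lesssim\lambda^\eta,\qquad\|\dot J(t)\Psi\|\lesssim\lambda^{-1+\eta}.
\end{equation}
The same bounds hold for the adjoints.

By the choice of $\chi$, the vector $J(t)^*\Psi$ has momentum $K\ge\lambda/2$ for large $\lambda$. Hence it has $K_+\ge\lambda/2$. Since $2iK_+J^*\Psi=\dot J^*\Psi+2iJ^*K_+\Psi$, it follows that
\begin{equation}\label{eq:Jstar}
\|J(t)^*\Psi\|\lesssim\lambda^{-1+\eta}.
\end{equation}
From \eqref{eq:ccr} we compute
\[
[J(t)^*,J(t)]=2i\int\bar\chi\chi'\,dy=:N_\chi,\qquad[J(t)^*,\dot J(t)]=iV''(t,|f_t|^2).
\]

Let $\mathcal{A}(s,t)=\la J(s)\Phi',J(t)\Phi\ra$. The commutators above, \eqref{eq:Jbounds} and \eqref{eq:Jstar} give
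\begin{align*}
\mathcal{A}(s,s)&=N_\chi\la\Phi',\Phi\ra+O(\lambda^{-2+2\eta}),\\
(\partial_2\mathcal{A})(t,t)&=i\la\Phi',V''(t,|f_t|^2)\Phi\ra+O(\lambda^{-2+2\eta})\\
&=i\lambda^{-1}\|\chi\|_2^2\la\Phi',V''(t,-t)\Phi\ra+O(\lambda^{-2+2\eta}),\\
\partial_1\partial_2\mathcal{A}(s,t)&=O(\lambda^{-2+2\eta}).
\end{align*}
We integrate twice, starting from the diagonal. For $|s|,|t|\le2T$ this yields
\[
\mathcal{A}(s,t)=N_\chi\la\Phi',\Phi\ra-\frac{i\|\chi\|_2^2}{\lambda}\int_t^s\la\Phi',V''(r,-r)\Phi\ra\,dr+O(\lambda^{-13/10}).
\]
Subtracting $\la\Phi',\Phi\ra$ times the same formula for the vacuum replaces $V''$ by $(V'')^\circ$ and removes the first term. Now average over $s\in[T,2T]$ and $t\in[-2T,-T]$ as in \eqref{eq:J}. Proposition \ref{prop:ray}(i) gives \eqref{eq:born}.
\end{proof}

\section{Proof of Theorem \ref{thm:rays}}\label{sec:rays}
Throughout this section $O$ satisfies the hypothesis of Theorem \ref{thm:rays}. We subtract a constant so that $\la O\ra=0$. For an exponentially decreasing function $w$ on $\Co$, define the moments and their generating series by
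\[
M_n[w]=\int z^nw(z)\,d^2z,\qquad\mathcal{R}[w](z)=\sum_{n\ge0}\frac{(n+1)M_n[w]}{z^{n+2}} .
\]
The hypothesis on $O$ enters only through the next proposition.

\begin{prop}\label{prop:rational}
Let $k\le3$, let $F_1,\dots,F_k$ be polynomials, and let $z_1,\dots,z_k$ be distinct. Put
\[
w(z)=\la O(z)F_1(z_1)\cdots F_k(z_k)\ra .
\]
\begin{enumerate}[(i)]
\item The series $\mathcal{R}[w]$ is the expansion at infinity of a rational function. Its poles lie among the $z_i$ and have order at most two.
\item Let $k=3$ and $z_3=0$, and let $z_1,z_2$ stay in a compact subset of $\Co\setminus\{0\}$. As $d=|z_1-z_2|\to0$, the coefficient of $(z-z_1)^{-2}$ in $\mathcal{R}[w]$ is bounded by $\ell(d)$.
\end{enumerate}
\end{prop}
\begin{proof}
(Step I.) We construct a local current. For $\Phi,\Phi'\in\cP\Omega$, Proposition \ref{prop:ray}(i) allows us to integrate $\la\Phi',(\partial_vO)(h_s)\Phi\ra$ over either half-line in $s$. By the Banach--Steinhaus theorem, the result is a tempered distribution in all the test functions. By hypothesis, the integral over the whole line vanishes when the test functions in $\Phi,\Phi'$ have compactly supported Fourier transforms. Hence it always vanishes. We may thus define a form on $\cP\Omega$ by
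\begin{equation}\label{eq:T}
\mathsf{T}(u,v)=\int_{-\infty}^0\partial_vO(u+s,v)\,ds=-\int_0^\infty\partial_vO(u+s,v)\,ds .
\end{equation}
It satisfies $\partial_u\mathsf{T}=\partial_vO$ and has Lorentz spin two.

If a point is spacelike to $(u,v)$, it is spacelike to the whole of one of the two half-lines in \eqref{eq:T}. Therefore $\mathsf{T}$ is local relative to all Wick polynomials.

The vacuum expectation values containing one $\mathsf{T}$ are thus tempered, covariant and local, and they satisfy the spectrum condition. These are the only properties used in the construction of Schwinger functions from Wightman functions \cite{OS}. So there is a Schwinger function $\mathcal{T}(z)$ of $\mathsf{T}(z),F_1(z_1),\dots,F_k(z_k)$. It is real analytic at distinct points, covariant under rotations, and bounded by a power of the inverse distances. At Euclidean points we have $u=-i\bar z$ and $v=-iz$. Hence
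\begin{equation}\label{eq:dbar}
\bar\partial\mathcal{T}=\partial w\qquad\text{on }\Co\setminus\{z_1,\dots,z_k\}.
\end{equation}

(Step II.) We estimate $\mathcal{T}$. By \eqref{eq:T}, $\mathsf{T}(h)\Omega=K_-K_+^{-1}O(h)\Omega$. On vectors of mass $M$ we have $K_-K_+^{-1}\le4H^2/M^2$. Let $\rho$ be the K\"all\'en--Lehmann measure of $O$. It is supported in $M\ge m$, and
\[
\int M^{-2}d\rho=\int\la O(x)O(0)\ra\,dx<\infty .
\]
With $E=(p^2+M^2)^{1/2}$, it follows that
\[
\|e^{-rH/2}\mathsf{T}(0)\Omega\|^2\lesssim\int\frac{d\rho}{M^4}\int_\R E^3e^{-rE}dp\lesssim r^{-4}e^{-mr/2}.
\]

Suppose that a strip of width $r$ separates $z$ from all the $z_i$. Rotate it to a time slab and apply the Schwarz inequality at its middle. By \eqref{eq:log},
\begin{equation}\label{eq:Tbound}
|\mathcal{T}(z)|\le r^{-2}e^{-mr/4}\,\ell(\min\{r,d\}),\qquad d=\min_{i\ne j}|z_i-z_j| .
\end{equation}

(Step III.) Let $\mathcal{B}=\partial\bar\partial^{-1}$ be the Beurling transform. It is unitary on $L^2(\Co)$ and has kernel $-\pi^{-1}(z-z')^{-2}$. By Section \ref{sec:wick}, $w$ decays exponentially and $\|w\|_2\le\ell(d)$. By \eqref{eq:dbar}, the function
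\[
\mathcal{R}=\pi(\mathcal{T}-\mathcal{B}w)
\]
is holomorphic away from the $z_i$. The mean value property shows that it grows at most like a power at each $z_i$ and tends to zero at infinity. So it is rational. At infinity $\mathcal{T}$ decays exponentially, and expanding the kernel of $\mathcal{B}$ gives $\mathcal{R}=\mathcal{R}[w]$.

Let $z_i$ be an extreme point of the convex hull of $z_1,\dots,z_k$. For small $r$ there is a disc of radius $r$, centred at distance $2r$ from $z_i$, on which \eqref{eq:Tbound} applies. The quadratic mean of $\mathcal{R}$ on this disc is at most $r^{-2}\ell(r)$. So the pole at $z_i$ has order at most two.

This proves (i) unless there are three collinear points. But (i) says that $\mathcal{R}[w]\prod_i(z-z_i)^2$ has no negative powers of $z$. This is a recurrence for the moments, which are continuous in the $z_i$. Hence it holds for collinear points as well.

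For (ii), consider
\[
q(z)=z^2(z-z_1)^2(z-z_2)^2\mathcal{R}(z),
\]
a polynomial of degree at most four. On the disc of radius $d$ centred at $z_1+4dz_1/|z_1|$, the bound \eqref{eq:Tbound} holds with $r=d$. So the quadratic mean of $q$ there is at most $d^2\ell(d)$. After rescaling by $d$, the equivalence of norms on polynomials of degree at most four gives $|q(z_1)|\le d^2\ell(d)$. The coefficient in question is $q(z_1)z_1^{-2}(z_1-z_2)^{-2}$.
\end{proof}

For $k\ge1$ and $\bz=(z_1,\dots,z_k)$, consider the cumulant
\[
w(z;\bz)=\la O(z);\phi(z_1);\dots;\phi(z_k)\ra .
\]
It is the coefficient of $s_1\cdots s_k$ in the formal series
\begin{equation}\label{eq:gen}
\frac{\la O(z)\,\wick{\exp\sum_is_i\phi(z_i)}\ra}{\la\wick{\exp\sum_is_i\phi(z_i)}\ra},
\end{equation}
because the Wick ordering cancels in the quotient. In particular, it is defined when some of the $z_i$ coincide. Put
\[
\kappa_k=\int w(z;0,\dots,0)\,d^2z .
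\]

\begin{prop}\label{prop:kappa}
We have $\kappa_k=0$ for every $k\ge3$.
\end{prop}
\begin{proof}
Write $M_n(\bz)=M_n[w(\cdot\,;\bz)]$. By \eqref{eq:gen} and \eqref{eq:C1}, $M_n$ is a symmetric $C^1$ function. By \eqref{eq:clust}, the cumulant $w$ decays exponentially in the diameter of $\{z,z_1,\dots,z_k\}$, apart from logarithmic singularities at $z=z_i$. Hence $M_n(\bz)$ decays exponentially when one of the $z_i$ is fixed and the diameter of $\bz$ tends to infinity.

Let $\Delta_i$ and $\bar\partial_i$ act on $z_i$. Equation \eqref{eq:SD} gives, in the sense of distributions,
\begin{equation}\label{eq:Lap}
\Delta_iw(z;\bz)=w_i(z;\bz)-\delta(z-z_i)\,e_i(\bz).
\end{equation}
Here $w_i$ is the cumulant $w$ with $\phi(z_i)$ replaced by $V'(z_i)$. The function $e_i$ is the cumulant of $O'(z_i)$ and the fields $\phi(z_j)$, $j\ne i$.

The following lemma gives two exact relations between the first moments.

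\begin{lem}\label{lem:two}
Let $x\ne0$, and let $\bz$ be $(x,0,\dots,0)$ or $(x,x,0,\dots,0)$. Then
\begin{equation}\label{eq:relation}
3M_2(\bz)=2xM_1(\bz).
\end{equation}
\end{lem}
\begin{proof}[Proof of Lemma \ref{lem:two}]
Take $\bz=(z_1,z_2,0,\dots,0)$ with $z_1,z_2,0$ distinct. At least one entry is $0$, since $k\ge3$. By Wick's theorem, $w,w_1,w_2$ are linear combinations of the functions in Proposition \ref{prop:rational}. The coefficients do not depend on $z$, and they are locally bounded by $\ell(|z_1-z_2|)$. So both conclusions of that proposition hold for $w,w_1,w_2$. With $z_0=0$, write
\[
\mathcal{R}[w]=\sum_{i=0}^2\Big(\frac{a_i}{(z-z_i)^2}+\frac{b_i}{z-z_i}\Big).
\]
The $a_i$ and $b_i$ are linear combinations of $M_0,\dots,M_4$, with coefficients rational in $z_1,z_2$. By \eqref{eq:Lap},
\[
\Delta_1\mathcal{R}[w]=\mathcal{R}[w_1]-\frac{e_1}{(z-z_1)^2}.
\]

The coefficient of $(z-z_1)^{-3}$ is $8\bar\partial_1a_1$ on the left and zero on the right. Thus $a_1$ is holomorphic in $z_1\in\Co\setminus\{z_2,0\}$. It decays exponentially as $z_1\to\infty$, so $a_1=0$. Likewise $a_2=0$.

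The coefficient of $(z-z_1)^{-2}$ on the left is now $4\bar\partial_1b_1$. By Proposition \ref{prop:rational}(ii) and symmetry,
\begin{equation}\label{eq:bbound}
|\bar\partial_1b_1|+|\bar\partial_2b_2|\le\ell(|z_1-z_2|)
\end{equation}
near any point $z_1=z_2\ne0$.

We next let $z_1$ and $z_2$ merge. The function $z^2(z-z_1)(z-z_2)\mathcal{R}[w]$ is a polynomial in $z$ of degree at most two. Its coefficients are $C^1$ in $(z_1,z_2)$, also across $z_1=z_2$. Denote this polynomial by $z^2g(z)$. Then
\[
\alpha:=(z_1-z_2)b_1=g(z_1),\qquad\beta:=b_1+b_2=\frac{g(z_1)-g(z_2)}{z_1-z_2}
\]
extend to $C^1$ functions on $\{z_1z_2\ne0\}$. Moreover,
\[
\bar\partial_1\alpha=(z_1-z_2)\bar\partial_1b_1,\qquad
\bar\partial_2\alpha=(z_1-z_2)(\bar\partial_2\beta-\bar\partial_2b_2).
\]
By \eqref{eq:bbound}, both derivatives vanish on the diagonal. So $x\mapsto\alpha(x,x)$ is holomorphic on $\Co\setminus\{0\}$. It decays exponentially at infinity, and is therefore zero.

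Now $\alpha(x,x)$ is the coefficient of $(z-x)^{-2}$ in $\mathcal{R}[w]$ for $\bz=(x,x,0,\dots,0)$. So for this $\bz$ the pole at $x$ is at most simple. Letting $z_1=x$ and $z_2\to0$ shows the same for $\bz=(x,0,\dots,0)$. In both cases the only other pole is at $0$, and its order is at most two by Proposition \ref{prop:rational}(i).

If $b$ is the residue at $x$, expansion at infinity gives $(n+1)M_n=bx^{n+1}$ for $n\ge1$. This implies \eqref{eq:relation}.
\end{proof}

We return to Proposition \ref{prop:kappa} and expand $M_1$ and $M_2$ at $\bz=0$. Euclidean invariance gives
\begin{equation}\label{eq:cov}
M_n(e^{i\theta}\bz)=e^{in\theta}M_n(\bz),\qquad M_n(x,\dots,x)=\kappa_kx^n .
\end{equation}
Since $M_1$ is symmetric and $C^1$, it follows that
\begin{equation}\label{eq:M1}
M_1(\bz)=\frac{\kappa_k}k\sum_iz_i+o(|\bz|).
\end{equation}

By \eqref{eq:Lap}, $\Delta_iM_2=M_2[w_i]-z_i^2e_i$. By Wick's theorem, $M_2[w_i]$ is a combination of functions of the form \eqref{eq:C1} with $n=2$, with logarithmically bounded coefficients. Each such function is $C^1$ and vanishes at $\bz=0$, by rotation invariance. Therefore
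\[
\Big|\sum_i\Delta_iM_2(\bz)\Big|\le|\bz|\,\ell\big(\min_{i\ne j}|z_i-z_j|\big)\qquad(|\bz|\le1).
\]
For every $q<\infty$, the $L^q$ mean of the right-hand side over $\{|\bz|\le r\}$ is $O(r^{1/2})$. Under this condition on the Laplacian, the pointwise Schauder estimate \cite{Caff} states that $M_2$ differs by $O(|\bz|^{5/2})$ from a polynomial of degree at most two in $\bz,\bar\bz$. By symmetry and \eqref{eq:cov},
\begin{equation}\label{eq:M2}
M_2(\bz)=c_1\sum_iz_i^2+c_2\sum_{i<j}z_iz_j+o(|\bz|^2).
\end{equation}

Insert \eqref{eq:M1} and \eqref{eq:M2} in the two cases of \eqref{eq:relation}, and let $x\to0$. We find
\[
3c_1=\frac{2\kappa_k}k,\qquad3(2c_1+c_2)=\frac{4\kappa_k}k .
\]
Thus $c_2=0$. The second identity in \eqref{eq:cov} now gives $\kappa_k=kc_1=\frac23\kappa_k$. Hence $\kappa_k=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rays}]
For real polynomials $F,G$ put
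\begin{equation}\label{eq:Pi}
\Pi(G,F)=\int_{\R^2}\la G(x);F(0)\ra\,dx .
\end{equation}
By \eqref{eq:gen} and Proposition \ref{prop:kappa}, we have, as formal series in $s$,
\[
\Pi(O,e^{s\phi})=\big(\kappa_1s+\tfrac12\kappa_2s^2\big)\la\wick{e^{s\phi}}\ra .
\]
In other words, $\Pi(O,F)=\kappa_1\la F'\ra+\frac12\kappa_2\la F''\ra$ for every polynomial $F$. By Proposition \ref{prop:sum}(i) and (ii) below, the polynomial
\[
G=O-\kappa_1V'-4\pi\kappa_2\Theta
\]
satisfies $\Pi(G,F)=0$ for all $F$. Take $F=G$. Proposition \ref{prop:sum}(iii) shows that $G$ is constant.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
We assume in this section that $W_\pm$ are onto. We use the following facts from the Haag--Ruelle theory \cite{Hepp,HPR}.

Take $B\in\cP$ with compact energy-momentum transfer near an isolated mass shell. Take a positive-frequency Klein--Gordon wave packet $f$ of that mass, smooth and compactly supported in momentum. Put $B_t=\int f(t,y)B(t,y)\,dy$. Then $\psi=B_t\Omega\in\cH_1$ does not depend on $t$. For a product $\mathbf{B}_t=B_{1,t}\cdots B_{n,t}$ with disjoint velocity supports, the following hold.
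\begin{enumerate}[(a)]
\item The vector $\partial_t\mathbf{B}_t\Omega$ is negligible in $|t|$, and
\[
\Phi^\pm:=\lim_{t\to\pm\infty}\mathbf{B}_t\Omega=W_\pm a^*(\psi_1)\cdots a^*(\psi_n)\Omega_0 ,
\]
where $\Omega_0$ is the Fock vacuum. These Fock vectors form a total set.
\item For some $\delta\in(0,1/3)$, the families $\mathbf{B}_t$ and $\partial_t\mathbf{B}_t$ are moderate in $|t|$ and live in
\[
\{(t',y):|t'-t|\le\delta|t|,\ |y|\le(1-3\delta)|t|\}.
\]
\item As $t\to\pm\infty$, the vacuum expectation of any product of operators $B_t$ and $B_t^*$ converges to its Fock value. Indeed, the truncated functions of order $l\ge3$ are $O(|t|^{1-l/2})$.
\end{enumerate}
We call $\Phi^-$ a \emph{regular in-state} and $\Phi^+$ a \emph{regular out-state}. They have bounded energy, and they are localized by (a) and (b).

\begin{prop}\label{prop:HR}
Fix $\mathbf{B}_t$, and let $\ve>0$ be sufficiently small. Choose $\zeta\in C_c^\infty((-\ve,\ve))$ equal to $1$ near $0$, and put $\xi^\pm=\zeta(K_+)J^\pm\Omega$. Then
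\[
J^\pm\Phi^\pm-W_\pm a^*(\psi_1)\cdots a^*(\psi_n)W_\pm^*\xi^\pm
\]
is negligible in $\lambda$.
\end{prop}
\begin{proof}
We treat the lower sign; the upper one is symmetric. The family $J^-$ is moderate in $\lambda$ and lives in
\[
\{-4T-1\le u\le-2T+1,\ |v|\le1\}.
\]
We have $J^-\Omega=\gamma(TK_+)J(0)\Omega$ with a fixed Schwartz function $\gamma$. So $J^-\Omega-\xi^-$ is negligible. It remains so after any power of $H$ is applied, because $H\le2K_++2\lambda$ on this vector.

Put $t_0=-T/10$. By (b), $\mathbf{B}_{t_0}$ lives in $\{|u|\le T/5,\ v\le-\delta T/5\}$. For large $\lambda$ this region is spacelike to that of $J^-$. Hence, up to negligible errors,
\[
J^-\Phi^-\approx J^-\mathbf{B}_{t_0}\Omega\approx\mathbf{B}_{t_0}J^-\Omega\approx\mathbf{B}_{t_0}\xi^- .
\]

Next let $t\le t_0$. Put $R=\delta|t|$ and $L=50/\delta$, and assume $\ve\le\ve_L$. We have $\xi^-=A\Omega$, where $A$ is an average of $u$-translates of $J^-$ with a fixed Schwartz weight. Since $T\le10|t|$, the family $A$ is moderate in $R$ and lives in $\{|u|\le LR,\ |v|\le R\}$, uniformly in $\lambda$.

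The family $Y=(\partial_t\mathbf{B}_t)^*\partial_t\mathbf{B}_t$ lives in $\{|u|\le LR,\ v\le-2R\}$, and $\omega(Y)$ is negligible by (a). By Proposition \ref{prop:escape}, $\|\partial_t\mathbf{B}_t\xi^-\|$ is negligible in $|t|$, uniformly in $\lambda$. Therefore
\[
\Xi=\lim_{t\to-\infty}\mathbf{B}_t\xi^-
\]
exists and differs negligibly from $\mathbf{B}_{t_0}\xi^-$.

It remains to identify $\Xi$. Let $\mathbf{C}_t\Omega\to W_-\Psi$ be any regular in-state. By (c), the vectors $\mathbf{B}_t^*\mathbf{C}_t\Omega$ are bounded. By (c) and the totality of the regular in-states, they converge weakly to $W_-a(\psi_n)\cdots a(\psi_1)\Psi$. Hence
\[
\la W_-\Psi,\Xi\ra=\lim_{t\to-\infty}\la\mathbf{B}_t^*\mathbf{C}_t\Omega,\xi^-\ra
=\la\Psi,a^*(\psi_1)\cdots a^*(\psi_n)W_-^*\xi^-\ra .
\]
Since $W_-$ is onto, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In an integrable theory $S$ commutes with every $k_\ve$. So it suffices to prove the second assertion. Suppose that $S$ commutes with $k_\ve$ for arbitrarily small values of $\ve$. For these values,
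\[
\mathcal{K}_\ve:=W_-k_\ve W_-^*=W_+k_\ve W_+^*
\]
is a single self-adjoint operator.

Let $\Phi$ be a regular in-state and $\Phi'$ a regular out-state. The vector $K_-\Phi$ is a finite sum of regular in-states, obtained by replacing one $\psi_i$ by $K_-\psi_i$. The same applies to $K_-\Phi'$. Choose $\ve$ as above, so small that Proposition \ref{prop:HR} applies to all these states and that $K_+>\ve$ on the spectral supports of their one-particle vectors.

The total value of $K_+$ in $\xi^\pm$ is at most $\ve$. Hence every particle in $W_\pm^*\xi^\pm$ has $K_+\le\ve$, and
\begin{multline*}
k_\ve\,a^*(\psi_1)\cdots a^*(\psi_n)W_\pm^*\xi^\pm\\
=\sum_ia^*(\psi_1)\cdots a^*(K_-\psi_i)\cdots a^*(\psi_n)W_\pm^*\xi^\pm .
\end{multline*}
The symmetry of $\mathcal{K}_\ve$ and Proposition \ref{prop:HR} now show that
\[
\la J^+K_-\Phi',J^-\Phi\ra-\la J^+\Phi',J^-K_-\Phi\ra
\]
is negligible in $\lambda$.

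Apply Theorem \ref{thm:born} to both terms. The vacuum terms cancel, and we obtain
\[
\int_\R\la\Phi',[K_-,V''(t,-t)]\Phi\ra\,dt=0 .
\]
Translates of regular states are regular, so the same identity holds on every parallel ray. In the notation of Proposition \ref{prop:ray},
\[
\la\Phi',Q_{V''}(\partial_vh)\Phi\ra=0\qquad\text{for all }h\in\mathcal{S}(\R^2).
\]

The regular out-states are total, so $Q_{V''}(\partial_vh)\Phi=0$. The regular in-states are also total. Hence Proposition \ref{prop:ray}(ii) gives $Q_{V''}(\partial_vh)\Psi=0$ for every localized $\Psi$ and every $h$.

Thus $O=V''$ satisfies the hypothesis of Theorem \ref{thm:rays}, and $V''$ is a linear combination of $1,V',\Theta$. Comparing degrees, we find that $V''$ is constant. This contradicts $\deg P\ge4$.
\end{proof}

\appendix
\section{Two Sum Rules}\label{sec:sum}
We prove here the properties of the form \eqref{eq:Pi} used in Section \ref{sec:rays}. Part (ii) is the Ward identity for dilations. It is a version of the sum rule of Delfino--Simonetti--Cardy \cite{DSC}, with $\Theta$ proportional to the trace of the stress tensor.

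\begin{prop}\label{prop:sum}
Let $F$ be a real polynomial.
\begin{enumerate}[(i)]
\item We have $\Pi(V',F)=\la F'\ra$.
\item We have $\Pi(\Theta,F)=\la F''\ra/(8\pi)$.
\item If $F$ is not constant, then $\Pi(F,F)>0$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\rho_\ve$ be a radial, compactly supported mollifier of scale $\ve$. Since $\nabla C(x)=-x/(2\pi|x|^2)+O(1)$, symmetrization in the two integration variables gives
\begin{equation}\label{eq:anom}
\lim_{\ve\to0}\int\rho_\ve(x)\,x\cdot\nabla(C*\rho_\ve)(x)\,dx=-\frac1{4\pi}.
\end{equation}
Put
\[
A=\wick{F(\phi(\rho_\ve))},\qquad A_1=\wick{F'(\phi(\rho_\ve))},\qquad\Pi(G,A)=\int\la G(x);A\ra\,dx .
\]
By \eqref{eq:C1}, $\Pi(G,A)\to\Pi(G,F)$ as $\ve\to0$. Fix $\theta\in C_c^\infty(\R^2)$ equal to $1$ on the unit disc.

Apply \eqref{eq:SD} to $A-\la A\ra$ with $h=\theta(\cdot/L)$, and let $L\to\infty$. By \eqref{eq:clust} we get $\Pi(V',A)=\la A_1\ra$. Letting $\ve\to0$ proves (i).

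For (ii), put $\delta=1/L$ and $X(x)=x\,\theta(x/L)$. Let $\phi_\delta$ and $V'_\delta$ be the convolutions of the fields $\phi$ and $V'$ with $\rho_\delta$. Apply \eqref{eq:SD} with $h=\rho_\delta(x-\cdot)$ to
\[
X(x)\cdot\nabla\phi_\delta(x)\,(A-\la A\ra),
\]
and integrate over $x$. The derivative $\partial_h\nabla\phi_\delta(x)$ vanishes by symmetry. Therefore
\begin{equation}\label{eq:ward}
\int\big\la X\cdot\nabla\phi_\delta\,(-\Delta\phi_\delta+V'_\delta);A\big\ra\,dx
=\int(\rho_\delta*\rho_\ve)\,\la X\cdot\nabla\phi_\delta\,A_1\ra\,dx .
\end{equation}
We let $L\to\infty$ with $\ve$ fixed, and consider the terms in turn.

Integration by parts gives
\[
-\int X\cdot\nabla\phi_\delta\,\Delta\phi_\delta\,dx
=\sum_{a,b}\int\partial_aX_b\Big(\partial_a\phi_\delta\,\partial_b\phi_\delta-\tfrac12\delta_{ab}|\nabla\phi_\delta|^2\Big)dx .
\]
The integrand vanishes for $|x|\le L$, because the tensor is traceless in two dimensions. So the covariance of this term with $A$ is $O(L^ce^{-mL})$, which tends to zero.

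Next, Wick's theorem gives
\[
\nabla\phi(x')\,V'(x'')=\wick{\nabla\phi(x')V'(\phi(x''))}+\nabla C(x'-x'')\,V''(x'').
\]
By Section \ref{sec:wick}, the covariance of the first term with $A$ is continuous and decays exponentially as $x',x''$ tend to infinity together. At $x'=x''=x$ it equals $\nabla\la V(x);A\ra$. So its contribution to \eqref{eq:ward} tends to $-2\Pi(V,A)$.

The second term contributes the integral of $\la V''(x'');A\ra$ against
\[
\int\big(X(x''+x)-X(x'')\big)\cdot\nabla(C*\rho_\delta)(x)\,\rho_\delta(x)\,dx .
\]
This weight is uniformly bounded, and it tends pointwise to $-1/(4\pi)$ by \eqref{eq:anom}. Altogether, the left-hand side of \eqref{eq:ward} tends to $-2\Pi(\Theta,A)$.

With $\sigma_\ve=-\operatorname{div}(x\rho_\ve)$, the right-hand side of \eqref{eq:ward} tends to
\[
\la\phi(\sigma_\ve)A_1\ra=\la\wick{\phi(\sigma_\ve)F'(\phi(\rho_\ve))}\ra
+\la\wick{F''(\phi(\rho_\ve))}\ra\int\sigma_\ve\,(C*\rho_\ve)\,dx .
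\]
Now let $\ve\to0$. The first term tends to zero by Proposition \ref{prop:reg}, since $\sigma_\ve$ has integral zero, bounded $L^1$ norm and shrinking support. The second tends to $-\la F''\ra/(4\pi)$ by \eqref{eq:anom}. This proves (ii).

Finally, $\la F(x);F(0)\ra\ge0$ by reflection positivity and rotation invariance. If $\deg F=k\ge1$, then Wick's theorem and Proposition \ref{prop:reg} show that this function is asymptotic to a positive multiple of $C(x)^k$ as $x\to0$. This proves (iii).
\end{proof}

\end{document}
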